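\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dy}{\,\mathrm dy}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\ds}{\,\mathrm ds}
\newcommand{\sg}{\mathsf{s}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\textit{#1}}}
\DeclareMathOperator*{\osc}{osc}

\title{A one-dimensional gas with Chapman--Enskog viscosity\\ can break down only at absolute zero}
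\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the one-dimensional Navier--Stokes--Fourier system for an ideal gas whose viscosity and heat conductivity grow like $\theta^\alpha$, in the whole range $\alpha\geq 1/2$ predicted by kinetic theory. We prove that a strong solution with arbitrarily large $H^1$ data can cease to exist only if its temperature reaches zero. No smallness of $\alpha$, of $\gamma-1$ or of the data is required. For laws such as $(\theta_*+\theta)^\alpha$ with $\theta_*>0$, every strong solution is global. For Maxwell molecules, $\alpha=1$, and compressive initial stress, the solution continues for all times as a vacuum-free, energy-conserving weak solution.
\end{abstract}

\section{Introduction}

A gas becomes more viscous when it is heated. Kinetic theory predicts that its viscosity and heat conductivity are both proportional to $\theta^\alpha$, where $\theta$ is the temperature and $\alpha>1/2$ for inverse power potentials \cite{CC}. The mathematical theory of large solutions has not kept pace with this fact, even in one space dimension. For constant coefficients, global solvability goes back to Kazhikhov and Shelukhin \cite{KS,Ka}. Their method tolerates a temperature-dependent conductivity \cite{JK,PZ}, but it needs a constant viscosity, and Jenssen and Karper \cite{JK} singled out this restriction as especially hard to remove. For $\mu\propto\theta^\alpha$ and $\kappa\propto\theta^\beta$, the main large-data results concern the following regimes.
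\begin{enumerate}[(i)]
\item \textit{Nearly isothermal gases}, whose adiabatic exponent $\gamma$ is close to $1$ in terms of the data \cite{LYZZ}.
\item \textit{Nearly constant viscosity}, that is, $\alpha$ small in terms of the data. See \cite{WZ}, where the coefficients also depend on the density, \cite{SZZ}, and the recent $H^1$ theory of \cite{WZh}.
\item \textit{Very hot gases}, whose far-field temperature is large in terms of the initial perturbation \cite{Hot}. This covers $\alpha=\beta>1/2$. The same paper reports a result on bounded intervals for $\alpha>2$, $\beta>2\alpha+4$, a range that excludes $\alpha=\beta$.
\end{enumerate}
Related Kelvin--Voigt models have been treated for viscosities that are almost constant \cite{Wi}, or bounded and concave \cite{Me}. Here we fix the gas first, with any $\alpha=\beta\geq1/2$ and any $\gamma>1$, and then allow arbitrary data.

\medskip\noindent\textbf{The PDEs system.} In the Lagrangian mass coordinate $x$, and with the gas constant equal to $1$, the equations read
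\begin{subequations}\label{eq:sys}
\begin{gather}
v_t=u_x,\qquad u_t=\sigma_x,\qquad c_v\theta_t=q_x+\sigma u_x,\\
\sigma:=\frac{\mu(\theta)u_x-\theta}{v},\qquad q:=\frac{\kappa(\theta)\theta_x}{v}.
\end{gather}
\end{subequations}
The unknowns are the specific volume $v>0$, the velocity $u$ and the temperature $\theta>0$. The function $\sigma$ is the stress, $-q$ is the heat flux, and $c_v=1/(\gamma-1)$ is a positive constant.

\subsection{Description of the model}
With $\Phi(r):=r-1-\log r$, the relative entropy and the density of entropy production are
\[
\mathcal E:=\int_\Omega\Big(\frac{u^2}{2}+\Phi(v)+c_v\Phi(\theta)\Big)\dx,\qquad
\Xi:=\frac{\mu u_x^2}{v\theta}+\frac{\kappa\theta_x^2}{v\theta^2}.
\]
We also use the collision frequency $\omega:=\theta/(\mu v)$. The definition of $\sigma$ is equivalent to
\begin{equation}\label{eq:logv}
(\log v)_t=\sigma/\mu+\omega .
\end{equation}

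\noindent\textbf{Boundary and initial conditions.} We work on $\Omega=\RR$, with far-field state $(1,0,1)$, or on $\Omega=\TT:=\RR/2\mathbb Z$, and we prescribe $(v,u,\theta)(0)=(v_0,u_0,\theta_0)$. Fixed insulated walls at $x=0,1$ reduce to the periodic case, by extending $u$ oddly and $v,\theta$ evenly.

\medskip\noindent\textbf{Choice of the transport coefficients.} We have in mind the powers $\theta^\alpha$ and Sutherland's law $\theta^{3/2}/(\theta+\theta_*)$, with $\kappa$ comparable to $\mu$. The quotient $\sqrt\theta/\mu$ is, up to a constant, the effective collision cross-section. Its boundedness is what our estimates use.

\subsection{Aim of the paper}
We show that vacuum, concentration of mass, overheating and gradient blow-up are all impossible as long as the temperature stays away from zero.

Our higher order estimates resemble those in Cavalleri's analysis \cite{Cav} of a viscoelastic tumour model with damage-dependent viscosity. There, a bound on the variable inside the viscosity allows one to test the momentum balance with the divergence of the viscous stress. The resulting estimate puts the quadratic strain term of the second equation in $L^2$, and the strain is recovered from its rate by integration in time. Similar steps appear in Section~\ref{sec:high}. In \cite{Cav} the first bound is supplied by a $p$-Laplacian with $p>d$. System \eqref{eq:sys} has no such term, and most of our work consists in doing without it.

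\medskip\noindent\textbf{Mathematical difficulties.}
\begin{itemize}
\item By \eqref{eq:logv}, the density is governed by $\int\sigma/\mu(\theta)\dt$ along a particle path. For constant $\mu$ this is a difference of momenta, which is Kazhikhov's observation. For variable $\mu$ we bound it by the entropy production, through a dyadic decomposition around the path in the spirit of paraproducts.
\item The decomposition counts the quadratic source terms once at every scale. We absorb this loss with a correction of Bellman function type, which exploits the sign of the entropy production.
\item An upper bound for $\theta$ requires continuity of $u$, whose proof requires an upper bound for $\theta$. We break the circle by intrinsic rescaling, in the sense of DiBenedetto \cite{DB}, at a point of maximal temperature.
\end{itemize}

\noindent\textbf{Plan of the paper.} Section~\ref{sec:main} contains the hypotheses and the statements. Section~\ref{sec:proof} contains the proofs.

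\section{Main results}\label{sec:main}
\subsection{Notation and preliminaries}
\textbf{Notation.} We write $\norm{\cdot}_r$ for the norm of $L^r(\Omega)$ and $\norm{\cdot}:=\norm{\cdot}_2$. Functions on $\TT$ are regarded as periodic functions on $\RR$. The symbol $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on the data, the coefficients and the finite time horizon. Other dependencies are shown by a subscript. We set
\[
X_T:=H^1(0,T;L^2)\cap L^2(0,T;H^2)\cap C([0,T];H^1),\qquad Q_\varrho:=(-\varrho,\varrho)\times(-\varrho^2,0],
\]
and $Q_\varrho(x,t):=(x,t)+Q_\varrho$.

\medskip\noindent\textbf{Useful results.} We rely on the following classical facts.

\begin{thm}\label{thm:par}
Let $a(x,t)$ be measurable with $\Lambda^{-1}\leq a\leq\Lambda$.
\begin{enumerate}[\rm(a)]
\item A bounded weak solution of $w_t=(aw_x+g)_x$ in $Q_1$, with $g$ bounded, is H\"older continuous in $\overline{Q}_{3/4}$. Exponent and norm depend only on $\Lambda$, $\sup|w|$ and $\sup|g|$ {\rm\cite[Ch.~III, \S10]{LSU}}.
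\item A non-negative continuous weak solution of $w_t=(aw_x)_x$ in $Q_{1/2}$ satisfies $w\leq C_\Lambda w(0,0)$ in $Q^-:=(-\frac14,\frac14)\times(-\frac15,-\frac1{10})$ {\rm\cite{Mo}}.
\item The fundamental solution of $w_t=(aw_x)_x$ on $\RR$ obeys a Gaussian upper bound. In particular, it is at most $C_\Lambda(|x-x'|+\sqrt{t-t'})^{-1}$ {\rm\cite{Ar}}.
\end{enumerate}
\end{thm}

\begin{lemma}[{\cite[Ch.~II, App.~B]{KiS}, \cite[Ch.~I, \S4]{DB}}]\label{lem:iter}
{\rm(a)} If $g\geq0$ is non-increasing and $h^4g(k+h)\leq Bg(k)^2$ for $k\geq k_0$ and $h>0$, then $g\big(k_0+4(Bg(k_0))^{1/4}\big)=0$.
{\rm(b)} If $0\leq A_{l+1}\leq B\,2^{12l}A_l^3$ and $A_0$ is small in terms of $B$, then $A_l\to0$.
\end{lemma}

\begin{lemma}[{consequence of \cite[Theorem 5]{Si}}]\label{lem:simon}
A family bounded in $L^\infty(\TT\times(0,T))$, in $L^2(0,T;H^1)$ and in $BV(0,T;H^{-2})$ is relatively compact in $L^2(0,T;C(\TT))$.
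\end{lemma}

\subsection{Hypotheses}
\begin{enumerate}[(H1)]
\item\label{H1} The functions $\mu,\kappa\in C^2(0,\infty)$ are positive, and $\mu'\geq0$. There is $K\geq1$ such that, for $\theta\geq1$,
\begin{equation}\label{eq:H}
\theta\mu'+\theta^2|\mu''|\leq K\mu,\qquad K^{-1}\mu\leq\kappa\leq K\mu,\qquad\sqrt\theta\leq K\mu .
\end{equation}
\item\label{H2} The data satisfy $v_0-1,\,u_0,\,\theta_0-1\in H^1(\Omega)$, $\inf v_0>0$ and $\inf\theta_0>0$.
\end{enumerate}
For global existence of strong solutions we add a condition at low temperatures.
\begin{enumerate}[(H1),resume]
\item\label{H3} The inequalities \eqref{eq:H} hold for all $\theta>0$.
\end{enumerate}

\begin{remark}
Let $\kappa$ be a multiple of $\mu$, and let $\alpha\geq1/2$. Then \ref{H1} holds for $\theta^\alpha$ and for Sutherland's law. Hypothesis \ref{H3} holds for $(\theta_*+\theta)^\alpha$ and $\mu_*+\theta^\alpha$ with $\theta_*,\mu_*>0$, and in the borderline case $\sqrt\theta$. It also holds for any law obeying \ref{H1}, once the law is frozen below an arbitrarily low temperature.
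\end{remark}

\subsection{Notions of solution and existence results}
\begin{defn}
A strong solution on $[0,T]$ is a triple with $v-1\in H^1(0,T;H^1)$, $u,\theta-1\in X_T$, $\inf v>0$ and $\inf\theta>0$ that satisfies \eqref{eq:sys} a.e.\ and takes the initial data.
\end{defn}

\begin{thm}\label{thm:crit}
Assume \ref{H1} and \ref{H2}. There is a unique strong solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then
\[
\liminf_{t\uparrow T^*}\ \inf_{x\in\Omega}\theta(x,t)=0 .
\]
\end{thm}

\begin{thm}\label{thm:global}
Assume \ref{H1}--\ref{H3}. Then $T^*=\infty$.
\end{thm}

For Maxwell molecules we can go past absolute zero. Here we use the Eulerian coordinate $y\in\TT_\ell:=\RR/\ell\mathbb Z$, where $\ell:=\int_\TT v_0$, and the density $\rho=1/v$. The data are transferred by $y=\int_0^xv_0$. With $E:=u^2/2+c_v\theta$, $\mu=\mu_0\theta$ and $\kappa=\kappa_0\theta$, the system becomes
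\begin{equation}\label{eq:eul}
\begin{gathered}
\rho_t+(\rho u)_y=0,\qquad(\rho u)_t+(\rho u^2+\rho\theta)_y=\mu_0(\theta u_y)_y,\\
(\rho E)_t+(\rho Eu+\rho\theta u)_y=\mu_0(\theta uu_y)_y+\tfrac{\kappa_0}{2}(\theta^2)_{yy}.
\end{gathered}
\end{equation}

\begin{thm}\label{thm:maxwell}
Let $\Omega=\TT$, $\mu=\mu_0\theta$ and $\kappa=\kappa_0\theta$, with $\mu_0,\kappa_0>0$. Assume \ref{H2} and $\sigma(\cdot,0)\leq0$. Then \eqref{eq:eul} has a distributional solution on $\TT_\ell\times[0,\infty)$ with the given data, which coincides with the strong solution on $[0,T^*)$. For every $T<\infty$,
\begin{gather*}
\rho\geq C_T^{-1},\qquad\rho\log\rho\in L^\infty(0,T;L^1),\qquad u\in L^\infty(\TT_\ell\times(0,T))\cap L^2(0,T;H^1),\\
\theta>0\ \text{a.e.},\qquad\sqrt\theta\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1).
\end{gather*}
Moreover, for a.e.\ $t$,
\begin{equation}\label{eq:entM}
\int_{\TT_\ell}\rho\Big(\frac{u^2}2+\Phi(1/\rho)+c_v\Phi(\theta)\Big)(t)\dy+\int_0^t\!\!\int_{\TT_\ell}\big(\mu_0u_y^2+4\kappa_0|(\sqrt\theta)_y|^2\big)\dy\ds\leq\mathcal E(0).
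\end{equation}
\end{thm}

\begin{remark}
The condition $\sigma(\cdot,0)\leq0$ says that the normal component of the pressure tensor is non-negative, as it is for every kinetic distribution function. It holds, for instance, for a gas released from rest with arbitrary density and temperature.
\end{remark}

\begin{remark}
We do not decide whether absolute zero is actually reached for the pure powers $\alpha>1/2$. Nor do we prove bounds uniform in time, or uniqueness of the weak solution after $T^*$.
\end{remark}

\section{Proof of the main results}\label{sec:proof}
\subsection{Local solutions and basic estimates}
\begin{lemma}\label{lem:local}
Let $\mu,\kappa\in C^2(0,\infty)$ be positive. If the $H^1$ norms in \ref{H2} are at most $M$ and $v_0,\theta_0\geq1/M$, there is a unique strong solution on an interval $[0,\tau]$ with $\tau=\tau(M)>0$.
\end{lemma}
\begin{proof}
Take $(u,\theta-1)$ in a ball of $X_\tau^2$, with the prescribed initial values. Put $v:=v_0+\int_0^tu_x$, $a:=\mu(\theta)/v$ and $b:=\kappa(\theta)/v$. Define $(\tilde u,\tilde\theta)$, with the same initial values, by
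\[
\tilde u_t-(a(0)\tilde u_x)_x=\big((a-a(0))u_x-\theta/v\big)_x,\qquad
c_v\tilde\theta_t-(b(0)\tilde\theta_x)_x=\big((b-b(0))\theta_x\big)_x+\sigma u_x .
\]
The spatial operators on the left are self-adjoint with domain $H^2$. Hence, for $\tau\leq1$, the $X_\tau$ norm of the solution is bounded by $C_M$ times the $H^1$ norm of the data plus the $L^2(L^2)$ norm of the right-hand side. For $w\in X_\tau$, interpolation gives
\[
\norm{w-w(0)}_{L^\infty(L^\infty)}+\norm{w_x}_{L^2(L^\infty)}+\Big\lVert\int_0^tw_x\Big\rVert_{L^\infty(H^1)}\lesssim\tau^{1/4}\norm{w}_{X_\tau}.
\]
So, for small $\tau$, the functions $v,\theta$ stay above $1/(2M)$, and the right-hand sides have norm and Lipschitz constant $O(\tau^{1/4})$ on the ball. The contraction principle gives existence. Any two strong solutions lie in a common ball, so it also gives uniqueness.
\end{proof}

For a strong solution, $u_x,\theta_x\in L^4(L^4)$ and $\sigma_x,q_x\in L^2(L^2)$. Together with density of smooth functions, this justifies the identities below.

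\step{Entropy estimate.} Multiplying \eqref{eq:sys} by $1-1/v$, $u$ and $1-1/\theta$, we get
\begin{equation}\label{eq:ent}
\mathcal E(t)+\int_0^tD\ds=\mathcal E(0),\qquad D:=\int_\Omega\Xi\dx .
\end{equation}
Hence there is $C_0$ such that
\begin{equation}\label{eq:C0}
\int_I(v+|\log v|+\theta)\dx\leq C_0\qquad\text{for every interval $I$ with $|I|\leq1$.}
\end{equation}
Suppose that the first two conditions of \eqref{eq:H} hold for all $\theta>0$. Then
\begin{equation}\label{eq:mux}
|(\sqrt\mu)_x|\lesssim\sqrt{v\,\Xi},\qquad\text{and so}\qquad\norm{\mu(\theta)}_\infty\lesssim1+D,
\end{equation}
because each unit interval contains a point where $\theta\leq C_0$.

\step{Comparison principle.} We have $\sigma u_x\geq-\theta^2/(4\mu v)$. Suppose that $\theta^2/(4\mu v)\leq g(\theta)$ with $g$ non-decreasing. Then
\begin{equation}\label{eq:comp}
\theta\geq\underline\theta,\qquad\text{where}\quad c_v\underline\theta'=-g(\underline\theta),\quad\underline\theta(0)=\inf\theta_0 .
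\end{equation}
This follows by testing the temperature equation with $(\underline\theta-\theta)_+$.

\subsection{A priori estimates for the specific volume}
From here to the end of Section~\ref{sec:high} we assume \ref{H1}--\ref{H3} and, aiming at a contradiction, $T^*<\infty$. Set
\[
S(x,t):=\int_0^t\frac\sigma\mu(x,s)\ds,\qquad n(t):=C_1+3\max_{s\leq t}\norm{S(s)}_\infty .
\]
By \eqref{eq:logv},
\begin{equation}\label{eq:repr}
v=e^{S}\Big(v_0+\int_0^t\frac\theta\mu\,e^{-S}\ds\Big),\qquad\int_0^t\omega\ds=\log\frac v{v_0}-S .
\end{equation}
We have $\theta/\mu\leq K^2\mu\lesssim1+D$. Moreover, \eqref{eq:comp} with $g=K\theta^{3/2}/(4\inf v)$ gives $\theta^{-1/2}\lesssim1+1/\inf v$, the infimum being taken up to time $t$. Hence we can fix $C_1\geq1$ so that, for all $x$ and $t$,
\begin{equation}\label{eq:n}
|\log v|\leq n,\qquad\log\theta\geq-n,\qquad\int_0^t\omega\ds\leq n .
\end{equation}
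The next estimate is the core of the paper.

\begin{prop}\label{prop:key}
For $0<m\leq1/2$ and $0\leq t_0<t_1<T^*$,
\[
\norm{S(t_1)-S(t_0)}_\infty\leq C\sqrt m\;n(t_1)+C_m\int_{t_0}^{t_1}(1+nD)\dt,
\]
where $C$ does not depend on $m$.
\end{prop}

\begin{proof}
By translation, it is enough to consider $x=0$. Implicit constants in this proof do not depend on $m$. Put $\nu:=\Xi+\omega$.

\step{Bounded state variables.} Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(\cdot-k)^2=1$, and set $\chi_k(\theta):=\chi(\log_4\theta-k)$. Let $\mathbf e_k=(1,0)$ for even $k$ and $\mathbf e_k=(0,1)$ for odd $k$. Define maps with values in $\mathbb C^2=\RR^4$ by
\[
A(u,\theta):=\sum_k\chi_k(\theta)e^{iu/2^k}\mathbf e_k,\qquad G(u,\theta):=\frac{i}{\mu(\theta)}\sum_k2^k\chi_k(\theta)e^{iu/2^k}\mathbf e_k .
\]
Cutoffs of equal parity have disjoint supports. For the real scalar product, therefore,
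\[
G\cdot A_u=1/\mu,\qquad G\cdot A_\theta=0 .
\]
On the support of $\chi_k$, $2^k$ is comparable to $\sqrt\theta$. So \eqref{eq:H} shows that $Z:=(A,G)$ satisfies $|\partial_u^j\partial_\theta^lZ|\lesssim\theta^{-j/2-l}$ for $j+l\leq2$.

We evaluate $Z$ along the solution and set $N:=2c_v\log\theta$. Each $Y\in\{Z,N\}$ obeys a balance law $Y_t=F^Y_x+f^Y$, with
\begin{gather*}
F^Z=Z_u\sigma+\frac{Z_\theta q}{c_v},\qquad f^Z=-(Z_u)_x\sigma-\frac{(Z_\theta)_xq}{c_v}+\frac{Z_\theta\sigma u_x}{c_v},\\
F^N=\frac{2q}\theta,\qquad f^N=2\Xi-\frac{2u_x}v .
\end{gather*}
Since $|u_x|/\sqrt\theta+|\theta_x|/\theta\lesssim\sqrt{v\Xi/\mu}$ and $|\sigma|/\sqrt\theta+|q|/\theta\lesssim\sqrt{\mu\nu/v}$, there is $C_2$ such that
\begin{equation}\label{eq:struct}
|Y_x|\lesssim\sqrt{v\Xi/\mu},\qquad|F^Y|\lesssim\sqrt{\mu\nu/v},\qquad|f^Y|\leq C_2\nu,\qquad f^N\geq\nu-2\omega .
\end{equation}
The last bound follows from $2|u_x|/v\leq\Xi+\omega$. The purpose of the construction is the identity
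\begin{equation}\label{eq:GF}
G\cdot F^A=\sigma/\mu .
\end{equation}

\step{Cutoffs.} Let $y(x,t):=\int_0^xv$, so that $y_x=v$ and $y_t=u-u(0,t)$. Put $L:=me^{-C_0/m}$. By Jensen's inequality and \eqref{eq:C0}, $|y|\leq L$ implies $|x|\leq m$.

Fix a smooth non-increasing $h$ with $h=1$ on $[0,\frac12]$ and $h=0$ on $[1,\infty)$. For $j\geq0$ define
\[
e_j:=\begin{cases}h(2^{\lceil j/2\rceil}y/L),&y\geq0,\\ h(2^{\lfloor j/2\rfloor}|y|/L),&y\leq0,\end{cases}\qquad\pi_j:=e_j-e_{j+1}\geq0 .
\]
Each $\pi_j$ is supported on one side of the origin, and $\sum_j\pi_j\leq1$. Set $L_j:=2^{-\lfloor j/2\rfloor}L$ and $I_j(t):=\{x:|y|\leq L_j\}$, and define
\begin{gather*}
H_j:=\frac1{L_j}\Big(\int_{I_j}\sqrt{v\nu}\dx\Big)^2,\qquad H_j^0:=\frac1{L_j}\Big(\int_{I_j}\sqrt{v\Xi}\dx\Big)^2\leq H_j,\\
\vartheta_j:=\min\Big\{1,\ \big(\min_{I_j}\mu\big)^{-1/2}\int_{I_j}\sqrt{v\Xi}\dx\Big\}.
\end{gather*}
The Cauchy--Schwarz inequality with weight $|y|^{1/2}$ gives $H_j\leq4\int_{I_j}(|y|/L_j)^{1/2}\nu\dx$, and similarly for $H_j^0$. Therefore
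\begin{equation}\label{eq:hardy}
\sum_jH_j\lesssim\int_{I_0}\nu\dx,\qquad\sum_jH_j^0\lesssim D .
\end{equation}
By \eqref{eq:struct} and \eqref{eq:mux},
\begin{equation}\label{eq:osc}
\osc_{I_j}Z+\min\Big\{1,\osc_{I_j}N\Big\}\lesssim\vartheta_j,\qquad\vartheta_j\max_{I_j}\sqrt\mu\lesssim\int_{I_j}\sqrt{v\Xi}\dx .
\end{equation}
Let $\phi\in\{e_j,e_{j+1},\pi_j\}$. Its derivatives vanish outside $I_j$ and satisfy $|\phi_x|\lesssim v/L_j$ and $|\phi_t|\lesssim L_j^{-1}\int_{I_j}|u_x|$. Also $|u_x|\leq K\sqrt{\mu v\Xi}$. Hence \eqref{eq:struct} and \eqref{eq:osc} yield
\begin{equation}\label{eq:flux}
\vartheta_j\int|F^Y||\phi_x|\dx\lesssim H_j,\qquad\vartheta_j|\phi_t|\lesssim H_j^0\,\mathbf 1_{I_j}.
\end{equation}

\step{Averages.} Write $\av Y_\phi:=\int Y\phi\dx\big/\int\phi\dx$ and $\av Y_j:=\av Y_{e_j}$. Then
\begin{equation}\label{eq:dav}
\Big(\int\phi\dx\Big)\ddt\av Y_\phi=\int\big(f^Y\phi-F^Y\phi_x+(Y-\av Y_\phi)\phi_t\big)\dx .
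\end{equation}
Put
\begin{gather*}
M_j:=\int e_j\dx,\qquad P_j:=\int\pi_j\dx,\qquad a_j:=P_j/M_j,\\
r_j:=a_jM_{j+1}=(1-a_j)P_j,\qquad\Delta_jY:=\av Y_{j+1}-\av Y_{\pi_j}.
\end{gather*}
Then $\av Y_{j+1}-\av Y_j=a_j\Delta_jY$ and $\sum_jr_j\leq M_0\leq2m$. We need two further bounds. The first is
\begin{equation}\label{eq:W}
\sum_ja_je_{j+1}\leq W(x):=\Big(3+\log\frac m{|x|}\Big)\mathbf 1_{\{|x|\leq m\}},\qquad\int(W+W^2)\dx\lesssim m .
\end{equation}
To see it, fix $x\neq0$ and let $J$ be the last index with $e_J(x)>0$. The case $J<2$ is trivial. Otherwise $e_{J-2}=1$ between $0$ and $x$, so $M_{J-2}\geq|x|$. Since $a_j\leq\min\{1,\log(M_j/M_{j+1})\}$, the sum is at most $2+\log(M_0/M_{J-2})\leq W(x)$.

The second bound is
\begin{equation}\label{eq:Nav}
\int_{I_j}|N|\dx+|I_j|\,\av{|N|}_\phi\lesssim n\qquad\text{for }\phi\in\{e_{j+1},\pi_j\}.
\end{equation}
Indeed, \eqref{eq:n} gives $|N|\lesssim n+\log(1+\theta)$ and $\int\phi\dx\gtrsim e^{-n}L_j\gtrsim e^{-2n}|I_j|$. Jensen's inequality and \eqref{eq:C0} then give $\av{\log(1+\theta)}_\phi\lesssim n+\log(1/|I_j|)$, and \eqref{eq:Nav} follows because $|I_j|\leq1$.

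\step{First functional.} Let $\sg(x):=\operatorname{sgn}x$ and
\[
\Psi_j:=\frac12\int(\sg-\av\sg_j)(A-\av A_j)\,e_j\dx .
\]
Since $\sg$ is constant on the support of $\pi_j$, splitting this covariance gives
\begin{equation}\label{eq:cov}
\Psi_j-\Psi_{j+1}=\tfrac12\,r_j\,\Delta_j\sg\;\Delta_jA,\qquad\text{so}\qquad|\Psi_j-\Psi_{j+1}|\leq r_j|\Delta_jZ| .
\end{equation}
Differentiating in time, we find
\begin{equation}\label{eq:Psi}
\Psi_j'=\frac12\int(\sg-\av\sg_j)\big(A_te_j+(A-\av A_j)\partial_te_j\big)\dx=T_j-F^A(0,t),
\end{equation}
where integration by parts on the two half-lines gives
\[
T_j=\frac12\int(\sg-\av\sg_j)\big(f^Ae_j-F^A\partial_xe_j+(A-\av A_j)\partial_te_j\big)\dx .
\]
The integral in \eqref{eq:Psi} is $O\big(\int_{I_j}(|A_t|+e^n|u_x|)\dx\big)$. Hence $T_j\to F^A(0,\cdot)$ in $L^1(t_0,t_1)$. Also $\av G_j\to G(0,\cdot)$ uniformly.

Define $B_k:=\sum_{j<k}\av G_j\cdot(\Psi_j-\Psi_{j+1})$. By \eqref{eq:cov}, $|B_k|\lesssim m$. Summation by parts gives
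\[
\av G_k\cdot T_k=-B_k'+\av G_0\cdot T_0+\sum_{j<k}\Big(a_j\Delta_jG\cdot T_{j+1}+\av G_j'\cdot(\Psi_j-\Psi_{j+1})\Big).
\]
We have $|\Delta_jZ|\lesssim\vartheta_j$ and $r_j\leq a_jM_j$. By \eqref{eq:flux}, \eqref{eq:dav} and \eqref{eq:cov}, the $j$-th summand is bounded by a constant times
\[
H_j+\int\nu\pi_j\dx+\mathcal X_j,\qquad\text{where}\quad\mathcal X_j:=a_j|\Delta_jZ|\int\nu e_{j+1}\dx .
\]
By Young's inequality, $|T_0|\lesssim\int_{I_0}\nu\dx+H_0+L^{-1}\max_{I_0}\mu$. We integrate in time, let $k\to\infty$, and use \eqref{eq:GF}, \eqref{eq:hardy} and \eqref{eq:mux}. The result is
\begin{equation}\label{eq:first}
|S(0,t_1)-S(0,t_0)|\lesssim m+\int_{t_0}^{t_1}\Big(\frac{1+D}L+\int_{I_0}\nu\dx+\sum_j\mathcal X_j\Big)\dt .
\end{equation}

\step{Second functional.} It remains to estimate $\sum_j\mathcal X_j$. Let $b_0:=2\sup|Z|$. For $\xi\in\RR$ and $b\in[0,b_0]$, set
\[
\lambda(\xi,b):=(b_0+C_2)\int_0^\xi|\tanh s|\ds+b\tanh\xi .
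\]
This $C^1$ function satisfies
\begin{equation}\label{eq:lam}
\lambda_\xi\geq b+C_2|\lambda_b|,\qquad\lambda_\xi+|\lambda_b|\lesssim\min\{1,|\xi|+b\},\qquad|\lambda|\lesssim|\tanh\xi|\,(1+|\xi|).
\end{equation}
Below, $\lambda$ and its derivatives are evaluated at $(\Delta_jN,|\Delta_jZ|)$. By \eqref{eq:osc}, we then have $\lambda_\xi+|\lambda_b|\lesssim\vartheta_j$ and $|\lambda|\lesssim\vartheta_j(1+|\Delta_jN|)$.

Apply \eqref{eq:dav} with $\phi=e_{j+1}$ and with $\phi=\pi_j$. For $Y\in\{Z,N\}$ this gives
\[
r_j(\Delta_jY)'=a_j\int f^Ye_{j+1}\dx+R_j^Y,\qquad\vartheta_j|R_j^Y|\lesssim H_j+\int\nu\pi_j\dx+nH_j^0,
\]
where the remainder is estimated by \eqref{eq:flux} and \eqref{eq:Nav}. Since $r_j=M_{j+1}P_j/(M_{j+1}+P_j)$, we have $|r_j'|\leq|M_{j+1}'|+|P_j'|$. The same two bounds then give $|r_j'\lambda|\lesssim nH_j^0$. Finally, by \eqref{eq:struct} and \eqref{eq:lam},
\[
\lambda_\xi f^N-|\lambda_b||f^Z|\geq|\Delta_jZ|\,\nu-C\omega .
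\]
Consequently,
\[
(r_j\lambda)'\geq\mathcal X_j-C\Big(a_j\int\omega e_{j+1}\dx+H_j+\int\nu\pi_j\dx+nH_j^0\Big).
\]
For $\Lambda_k:=\sum_{j<k}r_j\lambda(\Delta_jN,|\Delta_jZ|)$, the bounds \eqref{eq:hardy} and \eqref{eq:W} now give
\begin{equation}\label{eq:second}
\sum_{j<k}\mathcal X_j\leq\Lambda_k'+C\Big(\int\omega W\dx+nD\Big).
\end{equation}
Here we used $\int_{I_0}\nu\dx\leq D+\int\omega W\dx$.

By \eqref{eq:C0}, $\log(1+\theta)$ is bounded in $L^2(-m,m)$. Hence
\[
|\Lambda_k|\lesssim m+\int|N|\sum_j(a_je_{j+1}+\pi_j)\dx\lesssim m+\int\big(n+\log(1+\theta)\big)W\dx\lesssim\sqrt m\;n .
\]
By \eqref{eq:n} and \eqref{eq:W}, $\int_{t_0}^{t_1}\!\int\omega W\dx\dt\lesssim m\,n(t_1)$. We integrate \eqref{eq:second}, let $k\to\infty$, and insert the result in \eqref{eq:first}. This proves the proposition.
\end{proof}

\begin{prop}\label{prop:v}
On $\Omega\times[0,T^*)$ we have $v+1/v+1/\theta\leq C$, and $v$ is uniformly continuous.
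\end{prop}
\begin{proof}
Apply Proposition~\ref{prop:key} with $t_0=0$ and with $m$ so small that $3C\sqrt m\leq1/2$. This gives $n(t)\lesssim1+\int_0^tnD\ds$. By Gronwall's lemma and \eqref{eq:ent}, $n$ is bounded, and \eqref{eq:n} gives the first claim.

Now apply Proposition~\ref{prop:key} with $m$ arbitrarily small and $t_0$ close to $T^*$. We see that $S(t)$ converges uniformly as $t\uparrow T^*$. By \eqref{eq:repr}, so does $v(t)$. Since $v-1\in C([0,T];H^1)$ for every $T<T^*$, uniform continuity follows.
\end{proof}

\subsection{A priori estimates for the temperature}
\begin{lemma}\label{lem:u}
If $\Theta\geq1$ and $\theta\leq\Theta$ on $\Omega\times[0,t]$, then $|u|\lesssim\Theta^{1/4}$ there.
\end{lemma}
\begin{proof}
For $k\geq1+\norm{u_0}_\infty$, let $g(k)$ be the measure of the set of times $s\leq t$ with $\max u(s)>k$. By \eqref{eq:ent}, $\int_{\{u>1\}}\theta\dx\lesssim1$. By Proposition~\ref{prop:v}, $\mu/v\gtrsim1$ and $\theta^2/(\mu v)\lesssim\Theta^{1/2}\theta$. Testing the momentum balance with $w=(u-k)_+$, we obtain
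\[
\sup_{s\leq t}\norm w^2+\int_0^t\norm{w_x}^2\ds\lesssim\Theta^{1/2}g(k).
\]
Since $\norm w_\infty^4\lesssim\norm w^2\norm w_{H^1}^2$, it follows that $h^4g(k+h)\lesssim\Theta g(k)^2$. Lemma~\ref{lem:iter}(a) gives the upper bound. The lower bound is symmetric.
\end{proof}

\begin{prop}\label{prop:theta}
The temperature is bounded on $\Omega\times[0,T^*)$.
\end{prop}
\begin{proof}
Otherwise there are points $(x_i,t_i)$, with $t_i\uparrow T^*$, such that
\[
\Theta_i:=\theta(x_i,t_i)=\max_{\Omega\times[0,t_i]}\theta\to\infty .
\]
Put $\mu_i:=\mu(\Theta_i)$. Let $r_i>0$ be the largest $r$ such that $\theta\geq\Theta_i/2$ on $[x_i-r,x_i+r]\times[t_i-r^2/\mu_i,t_i]$. By \eqref{eq:C0}, $r_i\lesssim1/\Theta_i$, so these cylinders stay away from $t=0$.

\step{Rescaling.} We evaluate all functions at $(x_i+r_ix,\,t_i+r_i^2t/\mu_i)$, with $(x,t)\in\RR\times[-5,0]$, and omit the index $i$ on them. Set $z:=1-\theta/\Theta_i\in[0,1]$ and $w:=u/\Theta_i^{1/4}$. By Lemma~\ref{lem:u}, $w$ is bounded. By construction, $z(0,0)=0$, $z\leq1/2$ on $Q_1$, and
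\begin{equation}\label{eq:touch}
z=1/2\quad\text{at some point of }\overline Q_1 .
\end{equation}
The equations become
\[
w_t=(aw_x-P)_x,\qquad c_vz_t=(bz_x)_x+f,\qquad f:=-\Theta_i^{-1/2}(aw_x-P)w_x,
\]
where $a=\mu/(\mu_iv)$, $b=\kappa/(\mu_iv)$ and $P=r_i\theta/(\mu_i\Theta_i^{1/4}v)$. By \eqref{eq:H} and the monotonicity of $\mu$,
\[
a+b\lesssim1,\qquad P^2/a\lesssim r_i^2\Theta_i\lesssim1,\qquad a,b\gtrsim1\ \text{ on }Q_1 .
\]
In particular, $f\leq C$ and $|f|\lesssim\Theta_i^{-1/2}(aw_x^2+1)$. Caccioppoli's inequality for $w$ reads
\begin{equation}\label{eq:cacc}
\iint_{Q_\varrho(x,t)}aw_x^2\lesssim\varrho\Big(\osc_{Q_{2\varrho}(x,t)}w\Big)^2+\varrho^3 .
\end{equation}
Hence $f\to0$ in $L^1$ on compact subsets of $\RR\times(-5,0]$. By Proposition~\ref{prop:v}, along a subsequence, $v$ tends locally uniformly to a constant $v_\infty>0$.

\step{Smallness on $Q^-$.} By Theorem~\ref{thm:par}(a), $w$ is uniformly H\"older continuous in $\overline Q_{3/4}$, with some exponent $\delta\in(0,1)$. For $(x,t)\in Q_{1/2}$ and $\varrho\leq1/8$, \eqref{eq:cacc} then gives
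\[
\iint_{Q_\varrho(x,t)}|f|\lesssim\Theta_i^{-1/2}\varrho^{1+2\delta}.
\]
Replace $b$ by $1$ outside $Q_1$, and let $\Pi$ solve $c_v\Pi_t-(b\Pi_x)_x=f\mathbf 1_{Q_{1/2}}$ on $\RR\times(-1,0)$ with $\Pi(-1)=0$. The function $\Pi$ is continuous, because $f\in L^2$. Theorem~\ref{thm:par}(c) and a sum over dyadic $\varrho$ yield $|\Pi|\lesssim\Theta_i^{-1/2}$ on $Q_{1/2}$. We apply Theorem~\ref{thm:par}(b) to $z-\Pi+\sup_{Q_{1/2}}|\Pi|$ and obtain $z\lesssim\Theta_i^{-1/2}$ on $Q^-$.

\step{Smallness in measure.} Let $Y:=(\Theta_i\mu_i)^{-1}\int_\theta^{\Theta_i}\kappa$, regarded as a function of $z$. Then $bz_x=Y_x/v$ and $0\leq\mathrm dY/\mathrm dz\lesssim1$. Since $\mu(\Theta_i/2)\geq2^{-K}\mu_i$, we also have $z\lesssim Y\lesssim z$.

For $k\geq0$, the primitive $E_k(z):=\int_0^z(Y-k)_+$ satisfies $(Y-k)_+^2\lesssim E_k\lesssim\mathbf 1_{\{Y>k\}}$. Let $0\leq\eta\leq1$ be a cutoff with compact support in $\RR\times(-5,0]$. Testing the equation for $z$ with $(Y-k)_+\eta^2$, and using $f\leq C$, we find that $g:=(Y-k)_+\eta$ satisfies
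\begin{equation}\label{eq:DG}
\sup_t\int g^2\dx+\iint g_x^2\lesssim\big(1+\sup\eta_x^2+\sup|\eta_t|\big)\,\big|\{Y>k\}\cap\operatorname{supp}\eta\big| .
\end{equation}
With $k=0$, this bounds $Y_x$ locally in $L^2$. Along a subsequence, the weak-$*$ limits $\bar z,\bar Y$ of $z,Y$ therefore satisfy
\[
c_vv_\infty\bar z_t=\bar Y_{xx}\quad\text{in }\RR\times(-5,0),\qquad0\leq\bar z\leq1,\qquad\bar z\lesssim\bar Y\lesssim\bar z,\qquad\bar z=0\ \text{ on }Q^- .
\]
For $t\in(-\frac15,-\frac1{10})$, both limits vanish near $x=0$, so we may test with $e^{-\lambda|x|}$ for $\lambda\geq1$. The function $J:=\int\bar ze^{-\lambda|x|}\dx$ satisfies $J\leq2$ and $J'\geq\lambda^2J/C$. Hence, for every $l>0$,
\[
\int_{-l}^l\bar z(x,t)\dx\leq2\exp\Big(\lambda l-\frac{\lambda^2}C\Big(-\frac1{10}-t\Big)\Big).
\]
Letting $\lambda\to\infty$, we see that $\bar z$ vanishes at these times. Next, $\tilde J:=\int\bar z/\cosh x\dx$ satisfies $|\tilde J'|\lesssim\tilde J$ on $(-5,0)$, so $\bar z\equiv0$. As $Y\geq0$, we conclude that $Y\to0$ in $L^1(Q_2)$.

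\step{Uniform smallness.} Fix $k>0$, and let $k_l:=k(1-2^{-l-1})$ and $A_l:=|\{Y>k_l\}\cap Q_{1+2^{-l}}|$. We combine \eqref{eq:DG} with the inequality $\iint g^6\lesssim(\sup_t\int g^2)^2\iint g_x^2$ and obtain $A_{l+1}\leq C_k2^{12l}A_l^3$. Since $A_0\to0$ as $i\to\infty$, Lemma~\ref{lem:iter}(b) gives $Y\leq k$ on $\overline Q_1$ for large $i$. For small $k$, this contradicts \eqref{eq:touch}.
\end{proof}

\subsection{Higher order estimates and conclusion}\label{sec:high}
We now know that $v$ and $\theta$ lie between positive constants and that $u$ is bounded. By \eqref{eq:ent}, $u_x\in L^2(0,T^*;L^2)$. By Theorem~\ref{thm:par}(a), $u$ is uniformly H\"older continuous on $\Omega\times[T^*/2,T^*)$. We work on this time interval.

\step{Interpolation inequalities.} Put $\varsigma:=\sigma+1$ and $\beta:=(\theta-v)/\mu$, so that $u_x=v\varsigma/\mu+\beta$. By \eqref{eq:ent}, $\beta$ is bounded in $L^2\cap L^\infty$. Let $u^\epsilon$ be a spatial mollification of $u$. Then
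\[
\int\frac v\mu\varsigma^4\dx=-3\int\varsigma^2\sigma_x(u-u^\epsilon)\dx+\int\varsigma^3(u^\epsilon_x-\beta)\dx .
\]
As $\epsilon\to0$, $\norm{u-u^\epsilon}_\infty\to0$ uniformly in time. Also $\int|\varsigma|^3\leq\norm\varsigma_4^2\norm\varsigma$. Hence $U:=\norm{u_x}_4^2+\norm{u_x}$ satisfies
\begin{equation}\label{eq:U}
U^2\leq\delta\norm{\sigma_x}^2+C_\delta\big(1+\norm{u_x}^2\big)\qquad\text{for every }\delta>0 .
\end{equation}
The quadratic source obeys $\norm{\sigma u_x}\lesssim U$. With $\mathcal K:=\int_1^\theta\kappa$, we have $\int vq^4=\int q^3\mathcal K_x=-3\int\mathcal Kq^2q_x$. Therefore
\[
\norm q_4^2\lesssim\norm{q_x}\lesssim\norm{\theta_t}+U .
\]

\step{Higher order estimate for velocity and temperature.} As in \cite{Cav}, we test the momentum balance with a divergence of the stress, here $\sigma_x$. We test the temperature equation with $\mathcal K_t$. Writing $p=\theta/v$, we obtain
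\begin{align*}
\ddt\int\Big(\frac{\mu u_x^2}{2v}-(p-1)u_x\Big)\dx+\norm{\sigma_x}^2&=\int\Big(\Big(\frac\mu v\Big)_t\frac{u_x^2}2-p_tu_x\Big)\dx,\\
\ddt\int\frac{vq^2}2\dx+c_v\int\kappa\theta_t^2\dx&=\int\Big(\sigma u_x\kappa\theta_t-\frac{u_xq^2}2\Big)\dx .
\end{align*}
Since $|(\mu/v)_t|+|p_t|\lesssim|\theta_t|+|u_x|$, both right-hand sides are bounded by $C(U\norm{\theta_t}+U^2)$. We add the identities, use Young's inequality and \eqref{eq:U}, and integrate in time. As $p-1$ is bounded in $L^2$, this gives
\[
\sup_t\big(\norm{u_x}^2+\norm{\theta_x}^2\big)+\int_{T^*/2}^{T^*}\big(\norm{\sigma_x}^2+\norm{\theta_t}^2\big)\dt<\infty .
\]
In particular, $\norm\sigma_\infty\in L^2(T^*/2,T^*)$.

\step{Higher order estimate for the specific volume.} Differentiating $\mu v_t=v\sigma+\theta$ in $x$, we get $\mu v_{xt}=v\sigma_x+\sigma v_x+\theta_x-\mu'\theta_xu_x$. Thus
\[
\norm{v_{xt}}\lesssim\norm{\sigma_x}+(1+\norm\sigma_\infty)(1+\norm{v_x}),
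\]
and Gronwall's lemma bounds $\norm{v_x}$.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
If $T^*<\infty$, we have shown that the $H^1$ norms of $v-1$, $u$ and $\theta-1$ stay bounded, and that $v,\theta$ stay away from zero. Lemma~\ref{lem:local} then extends the solution beyond $T^*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Lemma~\ref{lem:local} provides the maximal solution. Suppose that $T^*<\infty$ and that $\theta\geq\theta_*$ on $\Omega\times[0,T^*)$, for some $\theta_*\in(0,1)$. Choose a smooth non-decreasing $\psi\geq\theta_*/4$ that is constant near $0$ and equals the identity on $[\theta_*/2,\infty)$. The coefficients $\mu\circ\psi$ and $\kappa\circ\psi$ satisfy \ref{H1} and \ref{H3}. By uniqueness, the corresponding global solution agrees with ours on $[0,T^*)$. By continuity, its temperature exceeds $\theta_*/2$ for some time after $T^*$. It therefore extends our solution, which contradicts maximality.
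\end{proof}

\subsection{An approximation scheme for Maxwell molecules}
We turn to Theorem~\ref{thm:maxwell}. Put $b:=1/\mu_0$ and $a:=\mu/v$, so that $\sigma=a(u_x-b)$.

\begin{lemma}\label{lem:sign}
For a strong solution, $\sigma(\cdot,0)\leq0$ implies $\sigma\leq0$.
\end{lemma}
\begin{proof}
Testing $u_{xt}=\sigma_{xx}$ with $\sigma_+$ gives
\[
\ddt\int\frac{\sigma_+^2}{2a}\dx+\norm{(\sigma_+)_x}^2=\int\frac{a_t\sigma_+^2}{2a^2}\dx\leq C\norm{a_t}\,\norm{\sigma_+}^{3/2}\norm{\sigma_+}_{H^1}^{1/2},
\]
where $C$ depends on the solution. Since $a_t\in L^2(L^2)$, Young's inequality and Gronwall's lemma give $\sigma_+=0$.
\end{proof}

Fix $0<\varepsilon<\min\{1/4,\frac12\min\theta_0\}$. We follow the strong solution until $\min\theta=\varepsilon$. By Theorem~\ref{thm:crit}, it cannot break down earlier. At that time we replace $\theta$ by $\max\{\theta,2\varepsilon\}$, keep $v$ and $u$, and restart. A restart preserves \ref{H2} and the inequality $u_x\leq b$.

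\begin{prop}\label{prop:approx}
Only finitely many restarts occur in $[0,T]$. The total heat that they add is $O(\varepsilon)$. Uniformly in $\varepsilon$,
\begin{equation}\label{eq:apx}
\mathcal E(t)+\int_0^tD\ds\leq\mathcal E(0),\qquad v+|u|\leq C,\qquad\int_0^T|\sigma(x,t)|\dt\leq C\quad\text{for all }x .
\end{equation}
\end{prop}
\begin{proof}
We first argue on any subinterval $[0,t]$ that contains finitely many restarts. We have $\Phi'\leq-1/(4\varepsilon)$ on $(0,2\varepsilon]$. So each restart lowers $\mathcal E$ by at least $1/(4\varepsilon)$ times the heat added. With \eqref{eq:ent}, this gives the first bound in \eqref{eq:apx} and the bound on the total heat.

By Lemma~\ref{lem:sign}, $v_t=u_x\leq b$, so $v$ is bounded and $\int_\TT|u_x-b|\dx=2b$. Since the mean of $u$ is conserved, $u$ is bounded as well.

The function $\Sigma:=\int_0^t\sigma\ds$ has bounded derivative $\Sigma_x=u-u_0$. Moreover,
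\[
\ddt\int_\TT v\Sigma\dx=-\int_\TT u(u-u_0)\dx+\int_\TT\mu\,(u_x-b)\dx .
\]
By \eqref{eq:mux}, the right-hand side is $O(1+D)$. Since $\int_\TT v=\ell$, it follows that $\Sigma$ is bounded. As $\sigma\leq0$, this is the last bound in \eqref{eq:apx}.

Finally, $\theta\geq\varepsilon$ gives $S\geq-C/\varepsilon$. By \eqref{eq:repr}, $v\geq v_\varepsilon$ for some constant $v_\varepsilon>0$. Now \eqref{eq:comp}, with $g=\theta/(4\mu_0v_\varepsilon)$, shows that consecutive restarts are at least $4c_v\mu_0v_\varepsilon\log2$ apart. So they cannot accumulate in $[0,T]$.
\end{proof}

\subsection{Compactness assertions and passage to the limit}
\begin{proof}[Proof of Theorem~\ref{thm:maxwell}]
We let $\varepsilon\to0$ along subsequences, which we choose diagonally in $T$.

\step{Compactness in mass coordinates.} By \eqref{eq:apx}, $u$ is bounded in $L^2(H^1)$, and $\sqrt\theta$ is bounded in $L^\infty(L^2)\cap L^2(H^1)$. By interpolation, $\theta$ is bounded in $L^3(L^3)\cap L^2(L^\infty)$. Since $u_t=\sigma_x$, Lemma~\ref{lem:simon} makes $u$ relatively compact in $L^2(0,T;C(\TT))$.

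For the temperature, we use the inequalities
\[
\theta/v\lesssim|\sigma|+\theta\,\Xi,\qquad|\sigma u_x|\lesssim|\sigma|+\theta\,\Xi .
\]
To check them, distinguish $u_x\leq b/2$ from $u_x>b/2$ in the first, and $u_x\geq-b$ from $u_x<-b$ in the second. For $\zeta(\theta):=\theta/(1+\theta)$ we have, between restarts,
\[
c_v\zeta(\theta)_t=(\zeta'q)_x-\zeta''\theta_xq+\zeta'\sigma u_x .
\]
The two inequalities above give
\[
|\zeta'q|+|\zeta''\theta_xq|+|\zeta'\sigma u_x|\lesssim\Xi+|\sigma| .
\]
The jumps at the restarts have total $L^1$ norm $O(\varepsilon)$. Thus Lemma~\ref{lem:simon} applies to $\zeta(\theta)$, and $\theta$ converges a.e. It follows that $\sqrt\theta$ converges in $L^2(L^2)$. By interpolation with the $L^2(H^1)$ bound, $\theta$ converges in $L^1(0,T;C(\TT))$.

\step{Eulerian coordinates.} The flow maps $y(x,t)=\int_0^xv_0+\int_0^tu\ds$ are uniformly Lipschitz, so they converge uniformly. By Jensen's inequality and \eqref{eq:C0}, an interval of mass $m\leq1$ has length at least $me^{-C_0/m}$. So the inverse maps $x(y,t)$ converge uniformly too. Their derivatives $\rho=x_y$ satisfy $\rho\geq1/C$ and are bounded in $L\log L$. Hence $\rho(t)$ converges weakly in $L^1$ for every $t$.

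In the variables $(y,t)$, the velocity still converges in $L^2(0,T;C(\TT_\ell))$ and the temperature in $L^1(0,T;C(\TT_\ell))$. Since $\mathrm dy\leq C\,\mathrm dx$, the temperature is bounded in $L^3(L^3)$, so it converges in $L^2(L^2)$. By \eqref{eq:apx}, $u_y$ and $(\sqrt\theta)_y$ converge weakly in $L^2(L^2)$.

\step{Passage to the limit.} The approximations satisfy \eqref{eq:eul}, up to a source in the energy equation that is a measure of mass $O(\varepsilon)$. Every term containing $\rho$ is the product of $\rho$ and a function that converges in $L^1(0,T;C(\TT_\ell))$, so it converges. The terms $\theta u_y$ and $\theta uu_y$ are products of a strongly and a weakly convergent sequence in $L^2(L^2)$, and $\theta^2$ converges in $L^1(L^1)$. The limit therefore solves \eqref{eq:eul} with the given data.

For a.e.\ $t$, both $u(t)$ and $\theta(t)$ converge uniformly. Inequality \eqref{eq:entM} then follows from \eqref{eq:apx} by lower semicontinuity. Here we use that $\rho\,\Phi(1/\rho)$ is convex, and we replace $\Phi(\theta)$ by $\min\{\Phi(\theta),k\}$ before letting $k\to\infty$. Since $\rho\geq1/C$, \eqref{eq:entM} implies $\theta>0$ a.e.

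Finally, if $T<T^*$ and $\varepsilon$ is small, no restart occurs in $[0,T]$. Hence the limit coincides with the strong solution on $[0,T^*)$.
\end{proof}

\end{document}
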